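\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\sgn}{sgn}

\title[Large cyclicity of Darboux systems]{Large cyclicity of Darboux systems with a many-saddle loop}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
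For all large $n$, at least $n^{\frac14\sqrt{\log n/\log\log n}}$ limit cycles can bifurcate, within plane systems of degree at most $n$, from the separatrix polygon of a Darboux integrable system. This is an explicit lower bound for the Hilbert number. Darboux centers also show that the Bautin ideal in degree $n$ needs at least $4^{(1-o(1))\sqrt n}$ generators.
\end{abstract}
\maketitle

\section{Introduction}

Let $\cF_{\ep,0}$ be a polynomial plane foliation with a Darboux first integral $P_1^{\ep_1}\cdots P_n^{\ep_n}$ and a period annulus bounded by a loop of saddles. For a deformation $\cF_{\ep,\delta}$ we write $Z(\ep)$ for the cyclicity of the closed annulus \cite{rous}. Bobie\'nski and Gavrilov \cite{bg} studied a quadratic system with two saddles and proved that $Z(\ep)$ has a bound which does not depend on the exponents. Their theorem is a counterpart, for limit cycles, of the local bounds on zeros of pseudo-Abelian integrals in \cite{bm,nov,bmn}. We ask how large such a uniform bound must be when there are $n$ saddles. We show that it is at least $\exp\big((\log n)^{3/2-o(1)}\big)$, even if all the $P_j$ have degree one.

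The question belongs to Hilbert's 16th problem. Let $\cH(n)$ be the supremum of the number of limit cycles of plane polynomial vector fields of degree at most $n$. A proof that $\cH(n)$ is finite is presented in \cite{oai}, and Smale \cite[Problem 13]{smale} asked whether $\cH(n)$ is bounded by a power of $n$. The classical lower bound has order $n^2\log n$ \cite{cl}. Liu, Qin and Sun \cite{lqs} obtained the order $n^{2.22}$ from compositions of power maps along a polycycle, and Lundberg \cite{lund} obtained the order $n^4$. In the other direction, the number of zeros of Abelian integrals has a polynomial upper bound \cite{dls}. Our estimate bounds $\cH(n)$ from below as well, and it measures by how much Smale's bound fails.

The main obstacle is that transition maps are monotone and that an orbit passes through each saddle region only once. So zeros cannot be multiplied by iterating a folding map. We use commutators instead, and prove that a rescaled displacement function can imitate any short arithmetic formula in the exponentials $e^{\alpha u}$. The limit form of the return map is the one familiar from Mourtada's work \cite{mour}, and it is also used in \cite{lqs}. Multiplication by commutators is an idea from complexity theory, see \cite{boc}.

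We then need a short formula with many real zeros. Koiran \cite{koi} conjectured a polynomial bound for sums of products of sparse polynomials. That conjecture and its version for Newton polygons \cite{kptt} are disproved in the preprint \cite{tau}, whose conclusion prompted Section \ref{sec:sum}. We use no statement from \cite{tau}, and give a direct construction with an explicit count. It reads the digits of a real number by maximizing quadratic functions, in the spirit of Carstensen \cite{cars}, and it extracts a coefficient by interpolation, a device due to Ben-Or. The gain comes from letting $m$ auxiliary variables serve $m^2$ digits. This resembles the reuse of occupied memory in catalytic computation \cite{bckls,cm}.

\section{Statement of the results}

Let $\Pi\subset\bbR^2$ be an open bounded convex polygon with sides $S_1,\dots,S_n$, numbered and oriented counterclockwise. Let $P_j$ be an affine function which vanishes on $S_j$ and is positive on $\Pi$. Let $\tau_j$ be an affine function which increases along $S_j$. For $\ep\in(0,\infty)^n$ and $\delta\in\bbR^n$ consider
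\begin{equation}\label{fol}
\cF_{\ep,\delta}:\quad \sum_{j=1}^n\Big(\prod_{i\neq j}P_i\Big)\,(\ep_j\,dP_j+\delta_j\,d\tau_j)=0 .
\end{equation}
This is the foliation of a polynomial vector field of degree at most $n-1$. For $\delta=0$ it has the first integral $H=\prod P_j^{\ep_j}$, and $\partial\Pi$ is a loop with $n$ saddles. The cyclicity $Z(\ep)$ is the supremum of the integers $N$ such that every neighborhood of $\overline\Pi$ contains $N$ limit cycles of $\cF_{\ep,\delta}$ for some arbitrarily small values of $\delta$. Thus $Z(\ep)\le\cH(n-1)$.

\begin{theorem}\label{th:main}
Let $m\ge3$, $w=(m+1)^m$ and $n\ge w^{3m+7}$. For every convex $n$-gon $\Pi$ there are exponents $\ep$ such that
\[
Z(\ep)\ge w^{m^2-2m-1}.
\]
Consequently, for all sufficiently large $n$,
\[
\cH(n)\ \ge\ \sup_\ep Z(\ep)\ \ge\ n^{\frac14\sqrt{\log n/\log\log n}} .
\]
\end{theorem}

The second result concerns the other end of a period annulus, the center. In complex coordinates and complex time, a vector field of degree at most $n$ whose linear part is a rotation takes the form
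\begin{equation}\label{res}
X=x\,\partial_x-y\,\partial_y+\text{terms of degrees }2,\dots,n .
\end{equation}
There is a unique formal series $F=xy+\sum_{i+j\ge3,\ i\neq j}F_{ij}x^iy^j$ such that $XF$ has the form $\sum_{j\ge1}v_j(xy)^{j+1}$. The focal values $v_j$ are polynomials in the coefficients of $X$, and they generate the Bautin ideal $\cB_n$. Bautin's method bounds the cyclicity of a center by the number of focal values needed to generate this ideal \cite{baut,rs}.

\begin{theorem}\label{th:bautin}
If $k\ge2$ and $n\ge k^2+k+1$, then every set of generators of $\cB_n$ has at least $\binom{2k-2}{k-1}$ elements. In particular, at least $4^{(1-o(1))\sqrt n}$ focal values are needed to generate $\cB_n$.
\end{theorem}

\begin{remark}
The constants in Theorem \ref{th:main} are not optimized, and the bound exceeds $n^4$ only for very large $n$. We do not know whether $\log\cH(n)$ is bounded by a power of $\log n$. Theorem \ref{th:bautin} concerns the ideal and not its radical, and it does not produce small limit cycles.
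\end{remark}

\section{The integrable foliation $\cF_{\ep,0}$}

In this section and the next one $\ep$ is fixed. The function
\[
\varphi=-\log H=-\sum_j\ep_j\log P_j
\]
has a positive definite Hessian on $\Pi$ and tends to $+\infty$ at $\partial\Pi$. So it has a single critical point, which we take as the origin of polar coordinates $(\rho,\theta)$. We choose the origin of angles so that $S_j$ corresponds to $\theta_{j-1}\le\theta\le\theta_j$, where $0=\theta_0<\dots<\theta_n=2\pi$. The boundary $\partial\Pi$ is a graph $\rho=r_\infty(\theta)$. Since $\partial_\rho\varphi>0$ away from the origin, the oval $\{\varphi=s\}$, $s>\varphi(0)$, is a graph $\rho=r(\theta,s)$ with $r$ analytic.

\begin{proposition}\label{pr:ovals}
As $s\to+\infty$, we have $r\to r_\infty$ and $\partial_sr\to0$ uniformly in $\theta$. The derivative $\partial_\theta r$ stays uniformly bounded, and it tends to $r_\infty'(\theta)$ for $\theta\notin\{\theta_0,\dots,\theta_n\}$.
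\end{proposition}

\begin{proof}
The sets $\{\varphi\le s\}$ exhaust $\Pi$, so $r\to r_\infty$ uniformly. From $\rho\,\partial_\rho P_j=P_j-P_j(0)$ we obtain
\[
D:=\rho\,\partial_\rho\varphi=\sum_j\ep_j\Big(\frac{P_j(0)}{P_j}-1\Big),\qquad
\partial_sr=\frac{\rho}{D},\qquad
\partial_\theta r=\frac{\rho}{D}\sum_j\ep_j\frac{\partial_\theta P_j}{P_j}.
\]
Near $\partial\Pi$ we have $D\ge c\sum_j1/P_j$ with $c>0$. Hence $\partial_sr\to0$ uniformly and $\partial_\theta r$ is bounded. When we approach an interior point of $S_j$, the $j$-th terms dominate both sums. Therefore $\partial_\theta r$ tends to $\rho\,\partial_\theta P_j/P_j(0)=-\partial_\theta P_j/\partial_\rho P_j=r_\infty'(\theta)$.
\end{proof}

\section{The perturbed foliation $\cF_{\ep,\delta}$ near the saddle loop}

For $\alpha>0$ the flow of the vector field $e^{\alpha u}\partial_u$ is
\begin{equation}\label{flow}
\Phi_\alpha^t(u)=u-\frac1\alpha\log(1-\alpha te^{\alpha u}).
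\end{equation}
It is a translation in the coordinate $e^{-\alpha u}$. Two such coordinates are related by a power map, which is the principal part of a Dulac map. We say that a real function has $N$ \emph{alternations} if it takes nonzero values of alternating signs at $N+1$ increasing points.

\begin{proposition}\label{pr:return}
Let $\alpha_j=1/\ep_j$ and $t_j\in\bbR$. Suppose that
$g=\Phi_{\alpha_n}^{t_n}\circ\dots\circ\Phi_{\alpha_1}^{t_1}$
is defined on a compact interval $J$, and that $g(u)-u$ has $N$ alternations on $J$. Then $Z(\ep)\ge N$.
\end{proposition}

\begin{proof}
Put $R_j=\prod_{i\ne j}P_i^{\ep_i/\ep_j}$. This function is continuous on $\overline\Pi$, positive inside $S_j$, and zero on all other sides. In particular $I_j=\int_{S_j}R_j\,d\tau_j>0$. As $1/P_j=e^{\alpha_j\varphi}R_j$, equation (\ref{fol}) can be written in $\Pi$ as
\[
d\varphi=\sum_j\delta_je^{\alpha_j\varphi}R_j\,d\tau_j .
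\]
For large $s$ we set
\[
\varphi=s+u,\qquad \delta_j=t_je^{-\alpha_js}/I_j,\qquad B_j=t_je^{\alpha_ju}R_j/I_j .
\]
The equation becomes $du=\sum_jB_j\,d\tau_j$. Let $\gamma(\theta,s)=r(\theta,s)(\cos\theta,\sin\theta)$. In the coordinates $(\theta,u)$ we get
\begin{equation}\label{ode}
\frac{du}{d\theta}=A_s(\theta,u):=\frac{\sum_jB_j\,d\tau_j(\partial_\theta\gamma)}{1-\sum_jB_j\,d\tau_j(\partial_s\gamma)},
\end{equation}
where $\gamma$ and its derivatives are taken at $(\theta,s+u)$.

Fix $U>0$. By Proposition \ref{pr:ovals} the denominator tends to $1$ uniformly on the annulus $|u|\le U$. So for large $s$ the foliation has no singular point there, and $A_s$ is analytic and bounded independently of $s$. For $\theta\in(\theta_{j-1},\theta_j)$ it converges, uniformly in $|u|\le U$, to
\[
A_\infty(\theta,u)=t_j\psi_j(\theta)e^{\alpha_ju},
\]
where $\psi_j\,d\theta$ is the restriction of $R_j\,d\tau_j/I_j$ to $S_j$. The function $\psi_j$ is bounded and nonnegative, and has integral $1$. Hence the equation $du/d\theta=A_\infty$ has the return map $g$.

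Choose $U$ so that the solutions of this limit equation which start in $J$ stay in $|u|\le U-1$. Let $C$ be a Lipschitz constant of $A_\infty$ in $u$ on $|u|\le U$. By dominated convergence,
\[
\Delta_s=\int_0^{2\pi}\sup_{|u|\le U}|A_s-A_\infty|\,d\theta\longrightarrow0 .
\]
By Gronwall's inequality, solutions of the two equations with the same initial value in $J$ differ by at most $e^{2\pi C}\Delta_s$ as long as they stay in $|u|\le U$. So for large $s$ the return map $g_s$ of (\ref{ode}) is defined and analytic on $J$, and $g_s\to g$ uniformly.

It follows that $g_s(u)-u$ has $N$ alternations for all large $s$. Being analytic and not identically zero, it has at least $N$ isolated zeros inside $J$. They give $N$ limit cycles in $\Pi$. As $s\to\infty$, the parameter $\delta$ tends to $0$ and these cycles tend to $\partial\Pi$.
\end{proof}

\section{Arithmetic with return maps}

\subsection{Sums and brackets}
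A \emph{word of length} $L$ is a family of maps
\[
g_\eta=\Phi_{\alpha_L}^{c_L\eta^{k_L}}\circ\dots\circ\Phi_{\alpha_1}^{c_1\eta^{k_1}},\qquad \alpha_j>0,\ k_j>0,\ c_j\in\bbR,
\]
which depends on a small parameter $\eta>0$. By (\ref{flow}), on any given disc in $\bbC$ each factor is holomorphic for small $\eta$ and tends to the identity. The inverse of a word is a word of the same length.

Let $\cV_L$ be the set of entire functions $v$ such that
\[
g_\eta(u)=u+\eta\,v(u)+o(\eta)\qquad(\eta\to0),
\]
locally uniformly on $\bbC$, for some word of length $L$. These functions are real on $\bbR$. Clearly $ce^{\alpha u}\in\cV_1$ for $\alpha>0$ and $c\in\bbR$. Since $c_j=0$ is allowed, $\cV_L\subset\cV_{L+1}$. Rescaling $\eta$ shows that $\cV_L$ is stable under multiplication by positive constants.

\begin{proposition}\label{pr:bracket}
If $v_1\in\cV_{L_1}$ and $v_2\in\cV_{L_2}$, then
\[
v_1+v_2\in\cV_{L_1+L_2},\qquad v_1v_2'-v_1'v_2\in\cV_{2(L_1+L_2)} .
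\]
\end{proposition}

\begin{proof}
Write the two words as $g=\id+\eta A$ and $h=\id+\eta B$. Then $A\to v_1$ and $B\to v_2$ locally uniformly, together with all derivatives. The word $h\circ g=\id+\eta(A+B\circ g)$ gives the sum. Next,
\begin{align*}
h\circ g-g\circ h&=\eta(B\circ g-B)-\eta(A\circ h-A)\\
&=\eta^2(v_1v_2'-v_1'v_2)+o(\eta^2).
\end{align*}
The derivative of $(g\circ h)^{-1}$ tends to $1$ locally uniformly. Therefore
\[
(g\circ h)^{-1}\circ h\circ g=\id+\eta^2(v_1v_2'-v_1'v_2)+o(\eta^2),
\]
and it remains to replace $\eta$ by $\sqrt\eta$.
\end{proof}

\subsection{Formulas}
\begin{definition}
Let $\cE_1\subset\cE_2\subset\cdots$ be the smallest increasing sequence of sets of functions of $u$ with the following properties.
\begin{itemize}
\item $ce^{\alpha u}\in\cE_1$ for all $c,\alpha\in\bbR$.
\item If $f_1\in\cE_{L_1}$ and $f_2\in\cE_{L_2}$, then $f_1+f_2\in\cE_{L_1+L_2}$ and $f_1f_2\in\cE_{2(L_1+L_2)}$.
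\end{itemize}
\end{definition}

By induction, $\cE_L$ is stable under multiplication by real constants. A product of $2^h$ elements of $\cE_L$ lies in $\cE_{4^hL}$. Inserting factors equal to $1$, we see that
\begin{equation}\label{prod}
\text{a product of at most $K$ elements of $\cE_L$ lies in $\cE_{4K^2L}$.}
\end{equation}

\begin{proposition}\label{pr:formula}
Let $f\in\cE_L$. For all large real $M$ there are entire functions $f_M$ such that $e^{Mu}f_M\in\cV_L$, and $f_M\to f$ locally uniformly as $M\to\infty$.
\end{proposition}

\begin{proof}
We use induction on the construction of $f$. If $f=ce^{\alpha u}$, take $f_M=f$ for $M>-\alpha$. For a sum, add the approximations of the two terms. If $f=f_1f_2$, let $A=(f_1)_{M/3}$ and $B=(f_2)_{2M/3}$, and put $v_1=e^{Mu/3}A$, $v_2=e^{2Mu/3}B$. Then
\[
\frac3M\,(v_1v_2'-v_1'v_2)=e^{Mu}\Big(AB+\frac3M\,(AB'-A'B)\Big).
\]
The left side lies in $\cV_{2(L_1+L_2)}$ by Proposition \ref{pr:bracket}. The last factor on the right tends to $f_1f_2$.
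\end{proof}

\begin{corollary}\label{cor}
Let $n\ge3$, and let $f\in\cE_n$ have $N$ alternations on $\bbR$. Then for every convex $n$-gon there are exponents $\ep$ with $Z(\ep)\ge N$.
\end{corollary}

\begin{proof}
Let the signs of $f$ alternate at $u_0<\dots<u_N$. Fix $M$ so large that $v=e^{Mu}f_M\in\cV_n$ has the same signs at these points. Let $g_\eta$ be a word of length $n$ for $v$. Fix $\eta$ so small that $g_\eta$ is defined on $[u_0,u_N]$ and $g_\eta(u_i)-u_i$ has the sign of $v(u_i)$ for all $i$. Now apply Proposition \ref{pr:return} with $\ep_j=1/\alpha_j$.
\end{proof}

\section{An exponential sum with many zeros}\label{sec:sum}

Throughout this section
\[
m\ge3,\qquad w=(m+1)^m,\qquad q=\frac1{10w},\qquad \Omega=\{0,1,\dots,w-1\}.
\]

\begin{proposition}\label{pr:sum}
Some $f\in\cE_L$ with $L=w^{3m+7}$ has $w^{m^2-2m-1}$ alternations on $\bbR$.
\end{proposition}

\subsection{Digits and auxiliary variables}
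The indices $a,b$ range over $\{1,\dots,m^2\}$. Let $\nu(a,b)$ be the least integer which is greater than $b$ and congruent to $a$ modulo $m$. To a string of digits $\xi\in\Omega^{m^2}$ we attach the numbers
\[
u(\xi)=\sum_bq^b\xi_b,\qquad p_a(\xi)=-\sum_bq^{\nu(a,b)+b}\,\xi_b .
\]
The map $\xi\mapsto u(\xi)$ is injective. The number $p_a(\xi)$ depends on $a$ only modulo $m$, so $p(\xi)$ is a vector in $\bbR^m$. Coordinates in $\bbR^m$ and $\bbZ^m$ will always be indexed modulo $m$. Put
\[
\kappa_a=q^{2a}(1-q^m),\qquad c_{ab}=q^b\big(q^{\nu(a,b)}-q^a\big)\quad\text{for }b\le a-m .
\]
In the second formula $b<\nu(a,b)\le a$. Hence
\begin{equation}\label{est}
\kappa_a\ge\tfrac9{10}\,q^{2a},\qquad 0\le w\,c_{ab}\le wq^{2b+1}=\tfrac1{10}\,q^{2b}.
\end{equation}
The construction rests on the identity
\begin{equation}\label{key}
q^au(\xi)+p_a(\xi)+\sum_{b\le a-m}c_{ab}\xi_b=\kappa_a\xi_a+r_a,\qquad 0\le r_a\le\tfrac1{10}\,q^{2a}.
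\end{equation}
To check it, note that the coefficient of $\xi_b$ in $q^au(\xi)+p_a(\xi)$ is $q^b(q^a-q^{\nu(a,b)})$. For $b\le a-m$ this is $-c_{ab}$. For $a-m<b<a$ it is zero, since $\nu(a,b)=a$. For $b=a$ it is $\kappa_a$, since $\nu(a,a)=a+m$. For $b>a$ it lies in $[0,q^{a+b}]$, and these terms add up to at most $q^{2a}(w-1)q/(1-q)\le q^{2a}/10$.

Thus the digit $\xi_a$ can be recovered from $u$, $p$ and the digits $\xi_b$ with $b\le a-m$. This recursion has depth only $m$.

\subsection{A quadratic function on a forest}
Let $T$ be the set of nonempty sequences $\sigma=(a_1,\dots,a_r)$ of indices with $a_{i+1}\le a_i-m$. The \emph{label} of $\sigma$ is $a(\sigma)=a_r$. If $r>1$, the \emph{parent} of $\sigma$ is $\sigma'=(a_1,\dots,a_{r-1})$. So $T$ is a forest with roots $(1),\dots,(m^2)$. A vertex with label $a$ has exactly one child with label $b$ for each $b\le a-m$, and no other children. A sequence in $T$ has at most one entry in each of the $m$ blocks $\{1,\dots,m\}$, $\{m+1,\dots,2m\}$, etc. Therefore
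\begin{equation}\label{size}
|T|<(m+1)^m=w .
\end{equation}
For $x\in\Omega^T$, $u\in\bbR$ and $p\in\bbR^m$ define
\[
E(x;u,p)=\sum_{\sigma\in T}\Big(x_\sigma\big(q^{a(\sigma)}u+p_{a(\sigma)}\big)-\tfrac12\kappa_{a(\sigma)}x_\sigma^2
+c_{a(\sigma')a(\sigma)}\,x_{\sigma'}x_\sigma\Big).
\]
Here and below, terms which involve $\sigma'$ are omitted when $\sigma$ is a root.

\begin{proposition}\label{pr:max}
For every $\xi$, the function $E(\,\cdot\,;u(\xi),p(\xi))$ attains its maximum on $\Omega^T$ only at the point $x^\xi$ given by $x^\xi_\sigma=\xi_{a(\sigma)}$.
\end{proposition}

\begin{proof}
Write $x=x^\xi+e$. On each edge of the forest we use
\[
x_{\sigma'}x_\sigma-x^\xi_{\sigma'}x^\xi_\sigma=e_{\sigma'}\,\xi_{a(\sigma)}+x_{\sigma'}\,e_\sigma ,
\]
and we assign the first term to $\sigma'$ and the second to $\sigma$. At $u=u(\xi)$, $p=p(\xi)$ this gives
\[
E(x)-E(x^\xi)=\sum_{\sigma\in T}\big(\beta_\sigma e_\sigma-\tfrac12\kappa_{a(\sigma)}e_\sigma^2\big),
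\]
where, with $a=a(\sigma)$,
\begin{align*}
\beta_\sigma&=q^au(\xi)+p_a(\xi)+\sum_{b\le a-m}c_{ab}\xi_b-\kappa_a\xi_a+c_{a(\sigma')a}\,x_{\sigma'}\\
&=r_a+c_{a(\sigma')a}\,x_{\sigma'} .
\end{align*}
By (\ref{est}) and (\ref{key}), $0\le\beta_\sigma\le q^{2a}/5<\kappa_a/2$. Since $e_\sigma$ is an integer, $|e_\sigma|\le e_\sigma^2$. So the term of $\sigma$ is negative unless $e_\sigma=0$.
\end{proof}

\subsection{Eliminating the auxiliary variables}
\begin{proof}[Proof of Proposition \ref{pr:sum}]
Define $W(x)\in\bbZ^m$ by $W_j(x)=\sum x_\sigma$, where the sum is over the vertices with $a(\sigma)\equiv j\pmod m$. Then
\begin{equation}\label{lin}
E(x;u,p)=E(x;u,0)+\langle W(x),p\rangle .
\end{equation}
By (\ref{size}) we have $0\le W_j(x)<w^2$, so $W$ takes at most $w^{2m}$ values. Hence there is a vector $W^*$ such that the set
\[
\Xi=\{\xi\in\Omega^{m^2}:\ W(x^\xi)=W^*\}
\]
has at least $w^{m^2-2m}$ elements. We order $\Xi$ by the values $u(\xi)$.

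Given signs $s_a(i)=\pm1$ for all indices $a$ and all $i\in\Omega$, put $\sgn(x)=\prod_as_a(x_{(a)})$. If these signs are independent and uniformly random, then for $\xi\neq\xi'$ we have $\sgn(x^\xi)\ne\sgn(x^{\xi'})$ with probability $1/2$. So we can fix them in such a way that $\sgn(x^\xi)$ changes at least $(|\Xi|-1)/2\ge w^{m^2-2m-1}$ times as $\xi$ runs through $\Xi$. For $\lambda>0$ let
\[
f(u)=\sum_{x:\ W(x)=W^*}\sgn(x)\,e^{\lambda E(x;u,0)} .
\]
Let $\xi\in\Xi$. By (\ref{lin}) and Proposition \ref{pr:max}, the point $x^\xi$ is the only maximum point of $E(\,\cdot\,;u(\xi),0)$ on the set $\{W=W^*\}$. Hence we can fix $\lambda$ so large that $f(u(\xi))$ has the sign $\sgn(x^\xi)$ for every $\xi\in\Xi$. Then $f$ has the required number of alternations.

It remains to show that $f\in\cE_L$. The function $f$ is the coefficient of $z^{W^*}$ in
\[
\Psi(u,z)=\sum_{x\in\Omega^T}\sgn(x)\,z^{W(x)}e^{\lambda E(x;u,0)},\qquad z\in\bbR^m .
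\]
This is a polynomial of degree less than $w^2$ in each $z_j$. By Lagrange interpolation, $f$ is a linear combination, with constant real coefficients, of the $w^{2m}$ functions $\Psi(\,\cdot\,,z)$ with $z\in\{1,\dots,w^2\}^m$. So it is enough to prove that each of them lies in $\cE_{w^{m+7}}$.

Fix such a $z$. For $y\in\bbR$ define functions $G_{a,y}$ of $u$ recursively by
\begin{equation}\label{rec}
G_{a,y}(u)=\sum_{i\in\Omega}z_a^{\,i}\,e^{\lambda(i(q^au+y)-\kappa_ai^2/2)}\prod_{b\le a-m}G_{b,\,ic_{ab}}(u).
\end{equation}
Summation over the forest, from the leaves to the roots, gives $\Psi=\prod_a\widetilde G_a$. Here $\widetilde G_a$ is the right side of (\ref{rec}) with $y=0$ and with the $i$-th term multiplied by $s_a(i)$.

The right side of (\ref{rec}) is a sum of $w$ products, each with at most $m^2$ factors. By (\ref{prod}) and induction on $r$, the functions $G_{a,y}$ and $\widetilde G_a$ with $a\le rm$ lie in $\cE_{(4m^4w)^r}$. One more application of (\ref{prod}) shows that $\Psi(\,\cdot\,,z)\in\cE_{L'}$ with $L'=(4m^4)^{m+1}w^m$. Finally, for $m\ge3$,
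\[
(4m^4)^{m+1}\le(m+1)^{5m+5}\le(m+1)^{7m}=w^7 . \qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{th:main}}

Put $n_m=(m+1)^{m(3m+7)}=w^{3m+7}$. If $n\ge n_m$, the function of Proposition \ref{pr:sum} belongs to $\cE_n$. Corollary \ref{cor} then gives exponents $\ep$ with $Z(\ep)\ge w^{m^2-2m-1}$. This is the first assertion.

For large $n$ let $m$ be the largest integer with $n_m\le n$. Both $\log n_m$ and $\log n_{m+1}$ are equivalent to $3m^2\log m$. Hence
\[
\log n\sim3m^2\log m,\qquad \log\log n\sim2\log m,\qquad m\sim\sqrt{\frac{2\log n}{3\log\log n}} .
\]
It follows that
\[
\log w^{m^2-2m-1}\sim m^3\log m\sim\frac m3\log n\sim\sqrt{\frac2{27}}\,\sqrt{\frac{\log n}{\log\log n}}\;\log n .
\]
Since $\sqrt{2/27}>1/4$ and $Z(\ep)\le\cH(n)$, the second assertion follows. \qed

\section{Proof of Theorem \ref{th:bautin}}

The operator $x\partial_x-y\partial_y$ multiplies $x^iy^j$ by $i-j$. So the series $F$ and the focal values are determined degree by degree for any formal vector field with this linear part, over any commutative $\bbC$-algebra. They all vanish if and only if the field has a formal first integral $G=xy+\cdots$. Indeed, given $G$, we can choose constants $e_j$ successively so that $G+\sum_{j\ge2}e_jG^j$ contains no monomial $(xy)^j$ with $j\ge2$, and this series is then $F$.

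Apply this criterion over the quotients of the algebra. It shows that the ideal of focal values does not change when the field is multiplied by a series with constant term $1$, or when we make a formal change of coordinates tangent to the identity.

We work over $\mathcal A=\bbC[\lambda_1,\dots,\lambda_k,\mu]/(\mu^2)$. Put
\[
\Lambda_i(x)=\int_0^x\frac{dt}{1-i\,t^k}\quad(i=1,\dots,k),\qquad \Lambda=\sum_{i=1}^k\lambda_i\Lambda_i,
\]
\[
Y=x\,\partial_x-y\Big(1+x\Lambda'(x)-\frac{\mu\,y^{k-1}}{1-y^k}\Big)\partial_y,
\qquad V=(1-y^k)\prod_{i=1}^k(1-i\,x^k).
\]
The field $VY$ has the form (\ref{res}) and degree $k^2+k+1\le n$. For $\mu=0$ it has the Darboux first integral $xye^{\Lambda(x)}$. The images of any generators of $\cB_n$ generate the ideal of focal values of $VY$ in $\mathcal A$, which is also that of $Y$.

In the coordinates $x$ and $\tilde y=ye^{\Lambda(x)}$ we have $Y\equiv x\partial_x-\tilde y\partial_{\tilde y}$ modulo $\mu$, and
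\[
Y(x\tilde y)=\mu\,x\tilde y\sum_{j}\tilde y^{\,j}e^{-j\Lambda(x)},
\]
where $j$ runs over the positive integers congruent to $-1$ modulo $k$. As $\mu^2=0$, the nonresonant monomials are removed by adding to $x\tilde y$ a multiple of $\mu$, and this leaves the resonant ones unchanged. So the ideal of focal values is $\mu\mathcal J$, where $\mathcal J\subset\bbC[\lambda]$ is generated by the Taylor coefficients
\[
[x^j]\,e^{-j\Lambda}=\sum_{r\ge0}\frac{(-j)^r}{r!}\,[x^j]\,\Lambda^r,\qquad j\equiv-1\pmod k .
\]
It suffices to bound from below the number of generators of $\mathcal J$.

All exponents in the Taylor series of $\Lambda$ are congruent to $1$ modulo $k$. Hence $[x^j]\Lambda^r=0$ unless $r\equiv j\pmod k$. With $\mathfrak m=(\lambda_1,\dots,\lambda_k)$, it follows that $\mathcal J\subset\mathfrak m^{k-1}$, and that the image of $\mathcal J$ in $\mathfrak m^{k-1}/\mathfrak m^k$ is spanned by all the Taylor coefficients of $\Lambda^{k-1}$.

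These coefficients span the whole space. Otherwise a nonzero linear functional would annihilate them, and this would give a nonzero homogeneous polynomial $Q$ with $Q(\Lambda_1,\dots,\Lambda_k)\equiv0$. Analytic continuation around the point $x=i^{-1/k}$ adds a nonzero constant $\omega_i$ to $\Lambda_i$ and does not change the other functions. So $Q$ would vanish on $\omega_1\bbZ\times\dots\times\omega_k\bbZ$, which is impossible.

The space $\mathfrak m^{k-1}/\mathfrak m^k$ has dimension $\binom{2k-2}{k-1}$ and is annihilated by $\mathfrak m$. The images of any generators of $\mathcal J$ therefore span it over $\bbC$, and there are at least $\binom{2k-2}{k-1}$ of them. Taking $k=\lfloor\sqrt n\rfloor-1$ gives the last assertion. \qed

\end{document}
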